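\documentclass[a4paper, reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\md}{\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\nabla}
\newcommand{\bu}{\mathbf u}
\renewcommand{\d}{\partial}
\renewcommand{\L}{\mathcal L}
\renewcommand{\Im}{\mathrm{Im}\,}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Stability of de Sitter black holes]{Nonlinear stability of de Sitter black holes in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every subextremal Schwarzschild-de Sitter black hole, in every spacetime dimension at least four, is nonlinearly stable as a solution of the Einstein vacuum equation.
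Perturbations without any symmetry converge exponentially to a slowly rotating Myers-Perry-de Sitter black hole.
The first ingredient is a proof that all non-decaying quasinormal modes are pure gauge or changes of the black hole parameters, which was known only up to dimension six.
The second is an iteration over time intervals of logarithmic length, which turns this into nonlinear stability without constraint damping and without the Nash-Moser theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The exterior of a black hole with positive cosmological constant is bounded by two non-degenerate Killing horizons.
Linear waves on it are governed at late times by quasinormal modes, which in the framework of Vasy \cite{V13} are the mode solutions that are smooth across both horizons.
Petersen and Vasy \cite{PV21}, building on Galkowski and Zworski \cite{GZ21}, showed that such modes are real analytic at any non-degenerate Killing horizon of an analytic spacetime, in any dimension.
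As they emphasize, the modes matter for Einstein's equation because those that neither decay nor are pure gauge obstruct the stability of the black hole.
The purpose of this paper is to show that, for small angular momenta, there is no such obstruction in any dimension, and to deduce nonlinear stability.

In four dimensions, nonlinear stability of slowly rotating Kerr-de Sitter black holes is due to Hintz and Vasy \cite{HV18}.
Fang \cite{F21} gave a second proof, Hintz \cite{H18} treated charged black holes, and Hintz, Petersen and Vasy \cite{HPV25} reduced the full subextremal range to mode stability.
For vanishing cosmological constant we refer to \cite{DHRT21, KS23} and to the recent works of Hintz \cite{H26} and Szeftel \cite{S26} on the full subextremal Kerr family.

In higher dimensions even the expected answer is less clear.
Black strings \cite{GL93} and rapidly rotating black holes \cite{DFMSE09} have growing modes, and so do some static \emph{charged} de Sitter black holes from dimension seven on, according to \cite{KZ09, T16}.
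Kodama and Ishibashi \cite{KI03, IK03, KI04} reduced the linearized equation on static black holes to scalar master equations.
They excluded growing modes for the Schwarzschild metric in all dimensions (see also \cite{HKW20}), but for the Schwarzschild-de Sitter metric only in dimensions four, five and six, c.f.\ \cite{IK11}.
Beyond that there is numerical evidence up to dimension eleven \cite{KZ07} and a formal expansion in the inverse dimension \cite{T16}.
Nonlinear results, such as that of Holzegel \cite{Ho10}, assume symmetry.
To our knowledge, Theorem \ref{thm: nonlinear} is the first nonlinear stability theorem without symmetry for a black hole in dimension greater than four.

Section \ref{sec: master} gives a criterion which excludes non-decaying modes of a master equation.
In Section \ref{sec: modes} we verify it in all dimensions, and in Section \ref{sec: rotation} we pass to small angular momenta.
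The nonlinear iteration is carried out in Section \ref{sec: nonlinear}, using an energy estimate proven in Appendix \ref{sec: energy}.

\subsection{Myers-Perry-de Sitter spacetimes}

Fix $n \geq 2$ and $\lambda > 0$.
We consider Einstein's equation
\begin{equation} \label{eq: Einstein}
	\Ric(g) = (n+1)\lambda g
\end{equation}
in spacetime dimension $n+2$, with sign convention $(-,+,\dots,+)$.
A mass $m > 0$ is \emph{subextremal} if
\[
	\mu(r) := 1 - \frac{2m}{r^{n-1}} - \lambda r^2
\]
has two simple positive roots $r_e < r_c$.
Since $\mu'' < 0$, the function $\mu$ has a unique and non-degenerate maximum $\mu_{\max} = \mu(r_{\max})$.
Hence
\[
	f(r) := \mathrm{sgn}(r - r_{\max}) \sqrt{1 - \mu(r)/\mu_{\max}}
\]
is real analytic, with
\begin{equation} \label{eq: f}
	f(r_e) = -1, \qquad f(r_c) = 1, \qquad f \mu' \leq 0.
\end{equation}
The \emph{Schwarzschild-de Sitter metric}, extended over the future event horizon and the future cosmological horizon, is
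\begin{equation} \label{eq: SdS}
	g_0 = - \mu \,\md t^2 - 2 f \,\md t\, \md r + \mu_{\max}^{-1} \md r^2 + r^2 g_{S^n}.
\end{equation}
The usual static time is $t + \int f/\mu \,\md r$.
We fix a small $\delta > 0$, with $r_e > 2\delta$ and $\lambda (r_c + 2\delta)^2 < 1$, and set
\[
	X := [r_e - \delta, r_c + \delta] \times S^n, \qquad X' := [r_e - 2\delta, r_c + 2\delta] \times S^n.
\]
The level sets of $t$ are spacelike, and so are the boundaries of $\R \times X$ and $\R \times X'$.
Future directed causal curves can cross these boundaries only outwards.
We view $X'$ as a shell in $\R^{n+1}$, and we take components and derivatives of tensors in the Cartesian coordinates $(t,x)$.

The rotating black holes, found in general by Gibbons, L\"u, Page and Pope \cite{GLPP05} (see also \cite{HHOY07}), are parametrized by a mass and a matrix $A \in \mathfrak{so}(n+1)$.
For $b = (m, A)$ and $\omega \in S^n$, put $\Xi := 1 - \lambda A^2$ and
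\begin{align*}
	\hat x &:= \left((r^2 - A^2)\Xi^{-1}\right)^{1/2} \omega, \qquad U := \det(r + A)\; \omega \cdot (r^2 - A^2)^{-1}\omega, \\
	\kappa_\pm &:= (\omega \cdot \Xi^{-1}\omega)\,\md t \pm \frac{r^2\, \omega \cdot (r^2 - A^2)^{-1}\omega}{1 - \lambda r^2}\,\md r - (\Xi^{-1}A\omega) \cdot \md \omega.
\end{align*}
The ingoing and outgoing forms of the \emph{Myers-Perry-de Sitter metric} are
\begin{equation} \label{eq: MP}
	g_b^\pm = -(1 - \lambda|\hat x|^2)\,\md t^2 + |\md \hat x|^2 + \frac{\lambda (\hat x \cdot \md \hat x)^2}{1 - \lambda |\hat x|^2} + \frac{2m}U \kappa_\pm^2.
\end{equation}
Between the horizons they are related by a map $(t,r,\omega) \mapsto (t + \Phi(r), r, e^{\Psi(r)}\omega)$, which depends smoothly on $b$.
We use $g_b^+$ near $r_e$ and $g_b^-$ near $r_c$, join them by cutting off $\Phi$ and $\Psi$, and shift $t$ by a fixed function of $r$.
This gives a smooth family $g_b$ of $t$-independent solutions of \eqref{eq: Einstein} on $\R \times X'$, defined for $b$ near $b_0 := (m,0)$, with $g_{b_0} = g_0$.
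For $n = 2$ it is the Kerr-de Sitter family.
Our first main result is:

\begin{thm} \label{thm: nonlinear}
Let $n \geq 2$, let $\lambda > 0$ and let $m$ be subextremal.
There is an $\alpha_0 > 0$, and for every $k \in \mathbb N$ there are $s \in \mathbb N$ and $\e_*, C > 0$, with the following property.
Assume that
\begin{itemize}
	\item $(\bar g, \bar k)$ is a smooth solution on $X$ of the constraint equations for \eqref{eq: Einstein},
	\item its distance in $H^s \times H^{s-1}$ to the data of $g_0$ on $\{t = 0\}$ is at most $\e$, where $0 < \e \leq \e_*$.
\end{itemize}
Then there are a smooth solution $g$ of \eqref{eq: Einstein} on $[0,\infty) \times X$, which induces $(\bar g, \bar k)$ on $\{t = 0\}$, and parameters $b$, such that
\[
	|b - b_0| + \sum_{|\beta| \leq k} \sup_{[0,\infty) \times X} e^{\alpha_0 t} \left|\d^\beta (g - g_b)\right| \leq C \e^{1/4}.
\]
\end{thm}

In particular, the slowly rotating Myers-Perry-de Sitter black holes are nonlinearly stable.

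\begin{remark}
The theorem covers all subextremal masses, but only small angular momenta.
Some restriction on the rotation is to be expected in high dimensions, by \cite{DFMSE09}.
As in \cite{HV18}, the statement concerns a neighborhood of the exterior region.
Unlike there, the size of the admissible perturbations depends on the number $k$ of derivatives for which convergence is asserted.
\end{remark}

\subsection{Quasinormal modes and the iteration}

\begin{definition}
A smooth complex tensor field $u$ on $\R \times X'$ is a \emph{generalized mode} of frequency $\sigma \in \mathbb C$ if $(\L_{\d_t} + i\sigma)^j u = 0$ for some $j \in \mathbb N$.
It is a \emph{mode} if one can take $j = 1$.
\end{definition}

We write $g_b'(b')$ for the derivative of $g_b$ in the direction $b'$.
Our second main result is the linear input for Theorem \ref{thm: nonlinear}:

\begin{thm} \label{thm: modes}
Let $n \geq 2$, let $\lambda > 0$ and let $m$ be subextremal.
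Let $h$ be a generalized mode of frequency $\sigma$, with $\Im \sigma \geq 0$, which solves the linearization of \eqref{eq: Einstein} at $g_0$.
Then
\[
	h = \L_\xi g_0 + g_{b_0}'(b'),
\]
where the vector field $\xi$ is a generalized mode of frequency $\sigma$, and $b' = 0$ unless $\sigma = 0$.
\end{thm}

The difficulty lies in the perturbations of scalar type.
Their master equation, in the form \eqref{eq: scalar master} below, has a potential that is negative on part of the exterior when $n \geq 5$ and the black hole is small.
Ishibashi and Kodama's method of $S$-deformation \cite{IK03} amounts to finding a positive supersolution.
The new point is an explicit supersolution which works for all dimensions, masses and harmonics at once, see Lemma \ref{le: supersolution}.

To pass to the nonlinear equation, we follow a perturbation of size $\e$ in wave gauge for a time $T$ proportional to $\log(1/\e)$.
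The gauge fixed equation may have growing modes, but $T$ is short enough for the linear approximation to remain valid.
At time $T$, the non-decaying part of the linear solution almost satisfies the gauge condition, because the nonlinear solution satisfies it exactly.
It is therefore almost a change of coordinates and parameters.
We remove it and start again with a perturbation of size $\e^{1+\vartheta}$, for a fixed $\vartheta > 0$.
The derivatives lost at the trapped set are recovered by interpolation, since all higher energies grow at one and the same exponential rate.

This replaces both the constraint damping and the Nash-Moser iteration of \cite{HV18}, and for $n = 2$ it gives a short new proof of stability.
Several ingredients are borrowed.
The dimension count in Section \ref{sec: rotation} follows \cite{HV18}, interpolation against growing higher norms is used in \cite{F21}, iteration over consecutive time slabs is used in \cite{DHRT22}, and the sign exploited in Appendix \ref{sec: energy} is the red-shift of Dafermos and Rodnianski \cite{DR13}.
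The one substantial result that we quote is the general linear theory in Theorem \ref{thm: linear}.

\section{Master equations across Killing horizons} \label{sec: master}

Write $g_0 = \tilde g + r^2 g_{S^n}$, where $\tilde g$ is a metric on the strip $\R_t \times [r_e - 2\delta, r_c + 2\delta]$.
In this section and the next, the indices $a, b$ refer to the strip, $\n_a$ is the connection of $\tilde g$ and $\Box := \n^a\n_a$.

\begin{lemma} \label{le: master}
Let $p > 0$ and $q$ be real analytic real valued functions of $r$.
Assume that there is a smooth function $\chi > 0$ on $[r_e, r_c]$ with
\begin{equation} \label{eq: supersolution}
	q\chi - (p\mu\chi')' > 0.
\end{equation}
If a generalized mode $\phi$ of frequency $\sigma$, with $\Im \sigma \geq 0$, solves $\n^a(p\n_a\phi) = q\phi$, then $\phi = 0$.
\end{lemma}

\begin{proof}
After applying a power of $\d_t + i\sigma$, we may assume that $\phi = e^{-i\sigma t}\hat\phi(r)$.
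The function $\hat\phi$ is real analytic.
Away from the horizons this follows from its ODE.
At the horizons it is a special case of \cite[Thm.~1.7]{PV21}, and also follows from the theory of regular singular points.
It thus suffices to show that $\hat\phi$ vanishes to infinite order at one point.

On $[r_e, r_c]$, the function $\phi/\chi$ solves an equation of the same form, with coefficients $p\chi^2$ and $\chi(q\chi - (p\mu\chi')')$.
So we may assume that $q > 0$ there.
Passing to the static time, we find that $v := \exp(i\sigma\int f/\mu\,\md r)\,\hat\phi$ solves
\[
	(p\mu v')' + (\sigma^2 p/\mu - q) v = 0 \quad \text{on } (r_e, r_c).
\]
If $\Im\sigma > 0$, then by \eqref{eq: f} both $v$ and $\mu v'$ vanish at the endpoints like a positive power of the distance.
We multiply by $\bar\sigma\bar v$, integrate and take imaginary parts, to get
\[
	\int_{r_e}^{r_c} \left( p\mu|v'|^2 + q|v|^2 + |\sigma|^2 p\mu^{-1}|v|^2 \right) \md r = 0.
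\]
If $\sigma = 0$, multiplication by $\bar v$ gives the same identity.
In both cases $v = 0$.

If $\sigma \in \R\setminus\{0\}$, then $p\mu\,\Im(\bar v v')$ is constant.
Its limits at $r_e$ and $r_c$ are $-\sigma p|\hat\phi|^2$ and $\sigma p|\hat\phi|^2$, so $\hat\phi(r_e) = 0$.
Differentiating the ODE for $\hat\phi$ a number $j - 1$ of times at $r_e$ expresses $(j\mu'(r_e) - 2i\sigma)\hat\phi^{(j)}(r_e)$ by lower derivatives.
Hence all derivatives vanish at $r_e$.
\end{proof}

We now introduce the coefficients that arise for scalar perturbations.
Given $L > 0$, put
\begin{equation} \label{eq: w}
	y := \frac{n(n+1)m}{r^{n-1}}, \qquad w := L - n + y = L + \frac n2 (r\mu' - 2\mu), \qquad c := \frac{n-2}n.
\end{equation}

\begin{lemma} \label{le: supersolution}
If $L \geq 2n$, then the assumptions of Lemma \ref{le: master} hold for
\[
	p = \frac{r^{2-n}}{w^2}, \qquad q = \frac{L\,(L - n - cy)}{r^2 w}\, p.
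\]
\end{lemma}

\begin{proof}
Set $j := L - 2n \geq 0$, $K := L(n-2)/2$ and $\nu := n(n-1)/2$.
We define $\chi$ on $[r_e, r_c]$ by
\[
	\frac{r\chi'}\chi = \eta := - \frac K{\hat w}, \qquad \hat w := w + \nu\mu > 0.
\]
From $r\mu' = 2\mu + \frac2n(y-n)$ and $rw' = -(n-1)y$ we get
\[
	r\hat w' = -2\nu(1-\mu), \qquad \frac{rp'}p = 1 + \frac{(n-1)(y - n - j)}w.
\]
Moreover, $L(L - n - cy) = L(j+2) - \frac{2K}n(y-n)$ and $\frac1w - \frac1{\hat w} = \frac{\nu\mu}{w\hat w}$.
Therefore
\begin{align*}
	\frac{r^2\left(q\chi - (p\mu\chi')'\right)}{p\chi}
		&= \frac{L(L-n-cy)}w - \frac2n(y-n)\eta - \mu\left(\eta^2 + r\eta' + \eta + \frac{rp'}p\eta\right) \\
		&= \frac{L(j+2)}w - \frac{(n-1)K\mu(y-n)}{w\hat w} - \frac{K\mu}{\hat w^2}\left(K - 2\nu(1-\mu)\right) \\*
		&\qquad + \frac{2K\mu}{\hat w} + \frac{(n-1)K\mu(y-n-j)}{w\hat w} \\
		&= \frac{L(j+2)}w - \frac{(n-1)Kj\mu}{w\hat w} - \frac{K\mu}{\hat w^2}(K - 2\nu - 2w).
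\end{align*}
With $z := \nu\mu/\hat w \in [0,1)$, the last line equals
\[
	\frac Lw \left( j + 2 - cjz - \frac c{n-1}\,z(1-z)(K - 2\nu - 2w) \right).
\]
Since $0 \leq c \leq 1$ and $K - 2\nu = \frac12(n-2)j - n \leq (n-1)j$, the bracket is at least
\[
	j + 2 - jz - jz(1-z) = 2 + j(1-z)^2 > 0. \qedhere
\]
\end{proof}

\section{Mode stability in all dimensions} \label{sec: modes}

The master equations below are those of \cite{KI03}.
We derive the scalar one in covariant form, in the spirit of \cite{COS13}, because we need it across the horizons and for generalized modes of frequency zero.

\begin{proof}[Proof of Theorem \ref{thm: modes}]
We expand $h$ in tensor, vector and scalar harmonics on $S^n$, of degree $\ell$, and put $L := \ell(\ell + n - 1)$.
The linearized equation decouples, so we treat one harmonic at a time.
For $\ell \geq 2$, the vector field $\xi$ will be read off from the coefficients of $h$, with factors polynomially bounded in $\ell$.
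The sum over $\ell$ therefore converges in $C^\infty$.
All master variables are obtained from $h$ by $t$-independent differential operators, so they are generalized modes of frequency $\sigma$.
Note also that a closed one-form on the strip which is a generalized mode has a primitive which is a generalized mode of the same frequency.

\textbf{Step 1: Tensor and vector perturbations.}
If $h = r^2\phi\, \mathbb T$, with a transverse trace-free harmonic $\mathbb T$, then $\ell \geq 2$ and the equation is
\[
	\n^a(r^n\n_a\phi) = Lr^{n-2}\phi.
\]
Lemma \ref{le: master}, with $\chi = 1$, gives $\phi = 0$.

Let $V$ be a divergence free vector harmonic, $\ell \geq 1$, and
\[
	h = 2r^2\beta_a V_A\,\md x^a\md x^A + r^2G\,\L_Vg_{S^n}.
\]
The vector field $\phi V$ changes $\beta$ by $\md\phi$ and $G$ by $\phi$, and $\L_Vg_{S^n} = 0$ if $\ell = 1$.
We may thus assume that $G = 0$.
The mixed components of the equation are
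\begin{equation} \label{eq: vector}
	\n^b\left(r^{n+2}(\md\beta)_{ba}\right) = (L-n)r^n\beta_a.
\end{equation}
Define $\Phi$ by $r^{n+2}\md\beta = \Phi\,\md t\wedge\md r$.
Dividing \eqref{eq: vector} by $r^n$ and applying $\md$ gives
\[
	\n^a(r^{-n}\n_a\Phi) = (L-n)r^{-n-2}\Phi.
\]
If $\ell \geq 2$, then $\Phi = 0$ by Lemma \ref{le: master}, and $\beta = 0$ by \eqref{eq: vector}.

If $\ell = 1$, then $\Phi$ is constant by \eqref{eq: vector}, and $V = (A\omega)\cdot\md\omega$ for some $A \in \mathfrak{so}(n+1)$.
By \eqref{eq: MP}, the solution $g_{b_0}'(0,A)$ is of this type, with $\beta_t = -2mr^{-n-1}$, so its $\Phi$ is non-zero.
After subtracting a multiple of it, $\beta$ is closed and $h$ is pure gauge.

\textbf{Step 2: The equations for scalar perturbations.}
For an arbitrary warped product $\tilde g + r^2g_{S^n}$, write $r_a := \n_ar$ and define
\begin{gather*}
	S_{ab} := \n_a\n_br - \tfrac12\tilde g_{ab}\Box r, \qquad \mathfrak m := r^{n-1}\left(1 - r^ar_a - \lambda r^2\right), \\
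	\Theta := (n-1)(1 - r^ar_a) - r\Box r - (n+1)\lambda r^2.
\end{gather*}
The trace-free part of $\Ric_{ab}$ is $-nS_{ab}/r$, and the spherical block of $\Ric - (n+1)\lambda g$ is $\Theta g_{S^n}$.
Differentiation gives the identity
\begin{equation} \label{eq: mass}
	\n_a\mathfrak m = r^{n-2}\Theta r_a - 2r^{n-1}S_{ab}r^b.
\end{equation}
For $g_0$ we have $S = 0$, $\Theta = 0$, $\mathfrak m = 2m$, $r^ar_a = \mu$ and $\Box r = \mu'$.
We write $Z := r^a\n_a$.

Let $Y$ be a scalar harmonic, with $\Delta Y = -LY$, and
\[
	h = H_{ab}Y\md x^a\md x^b + 2\beta_a\,\md x^a\md Y + 2r^2\left(\rho Yg_{S^n} + G\,\mathrm{Hess}\,Y\right).
\]
The vector field $W^aY\d_a + \phi\,\mathrm{grad}_{S^n}Y$ changes $\beta_a$ by $W_a + r^2\n_a\phi$ and $G$ by $\phi$.
We may thus assume that $\beta = 0$ and $G = 0$.
Let $\mathring H$ be the trace-free part of $H$ and put
\[
	\tau := \tfrac12\tr H + (n-2)\rho.
\]
A dot denotes linearization in the direction $\dot{\tilde g} = H$, $\dot r = r\rho$.
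In particular,
\begin{align}
	\dot{\mathfrak m} &= r^{n-1}\left(r\mu'\rho + H_{ab}r^ar^b - 2Z(r\rho)\right), \label{eq: m dot} \\
	(\Box r)\dot{} &= \Box(r\rho) - \n^a(H_{ab}r^b) + \tfrac12Z(\tr H). \label{eq: box dot}
\end{align}
The linearized Ricci tensor is $Y$ times that of the warped product, plus terms containing derivatives of $Y$.
These are $\frac L{2r^2}H_{ab}Y$ in the block of the strip, $-\tau\,\mathrm{Hess}\,Y + L\rho Yg_{S^n}$ in the spherical block, and the mixed block.
Now $\mathrm{Hess}\,Y = -Yg_{S^n}$ if $\ell = 1$, whereas it has a non-zero trace-free part if $\ell \geq 2$.
For $\ell \geq 1$ we therefore obtain, as in \cite{KI03},
\begin{gather}
	\dot S_{ab} = \frac L{2nr}\mathring H_{ab}, \qquad \dot\Theta = -L\rho - \tau, \qquad \tau = 0 \ \text{ if } \ell \geq 2, \label{eq: diagonal} \\
	r^{2-n}\n^b(r^{n-2}H_{ab}) - r\n_a(r^{-1}\tr H) = 2(n-1)\n_a\rho. \label{eq: mixed}
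\end{gather}
We introduce
\[
	\varrho := r^{n-2}\rho, \qquad \zeta := -\frac nL\dot{\mathfrak m}, \qquad \psi := \zeta - 2r\varrho.
\]
Since $\tau = 0$ unless $L = n$, the linearization of \eqref{eq: mass} reads
\begin{equation} \label{eq: zeta}
	\n_a\zeta = r^{n-2}\left(\mathring H_{ab}r^b + (n\rho + \tau)r_a\right).
\end{equation}
It follows that $r^{n-2}H_{ab}r^ar^b = Z\zeta - 2(n-1)\mu\varrho$.
Inserting this in \eqref{eq: m dot} gives
\begin{equation} \label{eq: rho}
	2w\varrho = -nZ\psi - \frac Lr\psi,
\end{equation}
with $w > 0$ as in \eqref{eq: w}.
Consequently, if $\psi = 0$ and $\tau = 0$, then $\rho$, $\zeta$, $\tr H$ and $\mathring H_{ab}r^b$ all vanish.
A trace-free symmetric tensor in two dimensions which annihilates a non-null vector is zero.
So $H = 0$ where $\mu \neq 0$, and hence everywhere.
It remains to achieve $\psi = \tau = 0$, and to treat $\ell = 0$.

\textbf{Step 3: Scalar perturbations with $\ell \geq 2$.}
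Here $\tau = 0$, and \eqref{eq: mixed} becomes $\n^b(r^{n-2}\mathring H_{ab}) = n\n_a\varrho$.
The divergence of \eqref{eq: zeta} is thus
\begin{equation} \label{eq: box zeta}
	\Box\zeta = 2nZ\varrho + n\mu'\varrho.
\end{equation}
Using \eqref{eq: m dot} and the derivative of $(n-1)(1-\mu) - r\mu' = (n+1)\lambda r^2$, we can write the equation $\dot\Theta = -L\rho$ as
\[
	r(\Box r)\dot{} = (L + r^2\mu'')\rho - \frac{(n-1)L}n r^{1-n}\zeta.
\]
On the other hand, \eqref{eq: box dot} and \eqref{eq: zeta} give
\[
	(\Box r)\dot{} = \Box(r\rho) + (n-2)\mu'\rho - r^{2-n}\left(nZ\varrho - \frac{n-2}r(Z\zeta - n\mu\varrho)\right).
\]
We compare the two expressions, commute $r^{n-2}$ through $\Box$ and substitute $\zeta = \psi + 2r\varrho$.
The result is
\[
	\Box(r\varrho) = nZ\varrho + \left(r\mu'' + \frac{n-2}r\left(\mu - \frac Ln\right)\right)\varrho - \frac{n-2}rZ\psi - \frac{(n-1)L}{nr^2}\psi.
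\]
We subtract twice this from \eqref{eq: box zeta}, so that $Z\varrho$ cancels.
As $rw' = \frac n2(r^2\mu'' - r\mu')$, we find
\[
	\Box\psi = \frac2{nr}\left((n-2)w - 2rw'\right)\varrho + \frac{2(n-2)}rZ\psi + \frac{2(n-1)L}{nr^2}\psi.
\]
Eliminating $\varrho$ by \eqref{eq: rho} gives
\[
	\Box\psi = \left(\frac{n-2}r + \frac{2w'}w\right)Z\psi + \frac L{r^2}\left(1 + \frac{2rw'}{nw}\right)\psi,
\]
that is,
\begin{equation} \label{eq: scalar master}
	\n^a(p\n_a\psi) = q\psi,
\end{equation}
with $p$ and $q$ as in Lemma \ref{le: supersolution}.
Since $L \geq 2(n+1)$, Lemmas \ref{le: master} and \ref{le: supersolution} show that $\psi = 0$.

\textbf{Step 4: Scalar perturbations with $\ell = 1$.}
The gauge transformations with $W_a = -r^2\n_a\phi$ preserve the form of $h$, because the term $G$ can be absorbed in $\rho$.
They change $\rho$ by $-rZ\phi - \phi$ and $\dot{\mathfrak m}$ by $r^{n-1}(2rZ\phi + 2\mu\phi - r\mu'\phi)$.
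Hence they change $\psi$ by
\[
	r^{n-1}(r\mu' - 2\mu + 2)\phi = 2(n+1)m\phi,
\]
and we may assume that $\psi = 0$.
Then $\rho = \zeta = 0$ by \eqref{eq: rho}, so $\tr H = 2\tau$ and $H_{ab}r^b = 0$ by \eqref{eq: zeta}.
By \eqref{eq: box dot}, the equation $\dot\Theta = -\tau$ says that $rZ\tau = \tau$.
Contracting \eqref{eq: mixed} with $r^a$ now gives
\[
	0 = -\mu'\tau - 2Z\tau + \frac{2\mu}r\tau = -\frac{2(n+1)m}{r^n}\tau.
\]
Thus $\tau = 0$.

\textbf{Step 5: Spherically symmetric perturbations.}
If $\ell = 0$, then $\dot S = 0$ and $\dot\Theta = 0$, so $\dot{\mathfrak m}$ is constant by \eqref{eq: mass}.
We make it vanish by subtracting a multiple of $g_{b_0}'(1,0)$, and we make $\rho$ vanish using the vector field $r\rho\,\d_r$.
Then $H_{ab}r^ar^b = 0$ and $(\Box r)\dot{} = 0$.
The vector field $Z = \mu\d_r - f\d_t$ vanishes nowhere and spans the kernel of the one-form $\d_t^\flat$.
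Hence $H = \theta\otimes\d_t^\flat + \d_t^\flat\otimes\theta$ for a unique smooth one-form $\theta$.
By \eqref{eq: box dot},
\[
	0 = -\d_t(\theta(Z)) + Z(\theta(\d_t)) = \md\theta(Z, \d_t).
\]
So $\md\theta = 0$ where $\mu \neq 0$, and hence everywhere.
If $\theta = \md\phi$, then $h = \L_{\phi\d_t}g_0$.
\end{proof}

\section{Quasinormal modes at small angular momenta} \label{sec: rotation}

We use the wave map gauge relative to $g_b$.
With the gauge vector field
\[
	\Upsilon_b(g)^\kappa := g^{\iota\nu}\left(\Gamma(g)^\kappa_{\iota\nu} - \Gamma(g_b)^\kappa_{\iota\nu}\right),
\]
the reduced Einstein equation for $g = g_b + u$ is
\begin{equation} \label{eq: reduced}
	-2\left(\Ric(g) - (n+1)\lambda g\right) + \L_{\Upsilon_b(g)}g = 0.
\end{equation}
It is a quasilinear wave equation with principal part $g^{\iota\nu}\d_\iota\d_\nu u$, and $u = 0$ is a solution.
Let $E_b$ and $D_b$ be the linearizations at $g_b$ of the first term in \eqref{eq: reduced} and of $\Upsilon_b$, and let $K_b\xi := \L_\xi g_b$.
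The linearization of \eqref{eq: reduced} is
\[
	L_b = E_b + K_bD_b, \qquad \text{and} \qquad E_bK_b = 0, \quad E_bg_b'(b') = 0.
\]
Both $L_b$ and $D_bK_b$ are the tensor wave operator of $g_b$ plus a term of order zero.

For Cauchy data $\bu = (u, \d_tu)|_{t=0}$, we let $\|\bu\|_s$ denote the norm in $H^s\times H^{s-1}$.
For a hypersurface $\Sigma$ we write
\[
	\|u\|_{s,\Sigma}^2 := \sum_{|\beta|\leq s}\int_\Sigma|\d^\beta u|^2,
\]
where all spacetime derivatives are included, and we abbreviate this by $\|u(t)\|_s$ if $\Sigma = \{t\}\times X'$.
We also put $I := [-1,1]\times X'$.

\begin{thm}[\cite{V13, H17, HV18}] \label{thm: linear}
There are $\alpha > 0$ and an integer $d \geq 3$ such that the following holds for $P_b = L_b$ and for $P_b = D_bK_b$, for every sufficiently large $s$, and uniformly for $b$ in a neighborhood of $b_0$ which depends on $s$.
Let $V(P_b)$ be the space of real solutions of $P_bv = 0$ which are finite sums of generalized modes with $\Im\sigma > -\alpha$.
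\begin{enumerate}
	\item[(i)] The space $V(P_b)$ is finite dimensional and has a basis depending continuously on $b$ in $C^s(I)$.
	For $b = b_0$, only frequencies with $\Im\sigma \geq 0$ occur.
	\item[(ii)] The solution of $P_bv = 0$ with smooth real Cauchy data $\mathbf v$ on $X'$ is a sum $v_0 + v_1$, where $v_0 \in V(P_b)$ and
	\[
		\|v_1(t)\|_{s+2} \leq Ce^{-\alpha t}\|\mathbf v\|_{s+d}, \qquad t \geq 0.
	\]
	\item[(iii)] There is a circle $|\sigma| = \sigma_0 < \alpha$ on which $\hat P_b(\sigma) := e^{i\sigma t}P_be^{-i\sigma t}$ is invertible on $C^\infty(X')$.
	If $F_b \in C^\infty(X')$ is continuous in $b$, then $\hat P_b(\sigma)^{-1}F_b$ is meromorphic inside the circle and, on it, continuous in $(b,\sigma)$ with values in $C^s(X')$.
\end{enumerate}
\end{thm}

The expansion (ii) is \cite[Thm.~2.1]{H17}, applied to $v$ times a cutoff in $t$.
That theorem is proven in every dimension, for arbitrary terms of order zero and for all stationary metrics near $g_0$.
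It rests on the Fredholm theory of \cite{V13} and the estimates at the trapped set of \cite{WZ11, D16}.
The uniformity and continuity in $b$ are the general perturbation theory of \cite[Sec.~2.7]{V13} and \cite[Sec.~5.1]{HV18}.
We have chosen $\alpha$ so small that, at $b_0$, neither operator has a quasinormal frequency with $-\alpha \leq \Im\sigma < 0$.

Theorem \ref{thm: linear} does not say what the elements of $V(L_b)$ are.
We show that those which almost satisfy the gauge condition are almost geometric:

\begin{prop} \label{prop: gauge}
Let $s$ be large and let $b$ be sufficiently close to $b_0$.
For every $v \in V(L_b)$ there are a smooth vector field $\xi$ and parameters $b'$ such that
\begin{align*}
	\|\xi\|_{C^{s+1}(I)} + |b'| &\leq C\|v\|_{L^2(I)}, \\
	\left\|v - K_b\xi - g_b'(b')\right\|_{C^s(I)} &\leq C\|D_bv\|_{L^2(I)},
\end{align*}
where $C$ is independent of $b$ and $v$.
\end{prop}

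\begin{proof}
With $P_b = D_bK_b$, define $\xi_b(b')$ as the real part of
\[
	-\frac1{2\pi i}\oint_{|\sigma| = \sigma_0}e^{-i\sigma t}\hat P_b(\sigma)^{-1}D_bg_b'(b')\,\frac{\md\sigma}\sigma.
\]
This is a finite sum of generalized modes with $|\sigma| < \alpha$.
It is linear in $b'$, continuous in $b$, and solves $D_bK_b\xi_b(b') = -D_bg_b'(b')$.
For $\xi \in V(D_bK_b)$ put
\[
	J_b(\xi, b') := K_b\left(\xi + \xi_b(b')\right) + g_b'(b').
\]
This tensor is annihilated by $E_b$ and $D_b$, so it belongs to $V(L_b)$.
Regarding $D_b$ as a map $V(L_b) \to L^2(I)$, we thus have $\operatorname{ran}J_b \subset \ker D_b$, and
\begin{equation} \label{eq: ranks}
	\operatorname{rank}J_b + \operatorname{rank}D_b \leq \dim V(L_b).
\end{equation}

We claim that equality holds at $b_0$.
If $v \in \ker D_{b_0}$, then $E_{b_0}v = 0$.
Applying Theorem \ref{thm: modes} to each frequency and taking real parts gives $v = K_{b_0}\tilde\xi + g_{b_0}'(b')$, where $\tilde\xi$ is a sum of generalized modes with $\Im\sigma \geq 0$.
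Since $D_{b_0}v = 0$, the vector field $\tilde\xi - \xi_{b_0}(b')$ lies in $V(D_{b_0}K_{b_0})$.
So $v \in \operatorname{ran}J_{b_0}$, as claimed.

By Theorem \ref{thm: linear}, $J_b$ and $D_b$ are continuous families of maps on spaces of fixed finite dimension, so their ranks are lower semicontinuous.
By \eqref{eq: ranks}, both ranks are therefore constant near $b_0$, and $\operatorname{ran}J_b = \ker D_b$.
Constant rank implies that the non-zero singular values are bounded from below.
Hence the $L^2(I)$-orthogonal projection of $v$ to $\ker D_b$ has distance at most $C\|D_bv\|_{L^2(I)}$ from $v$, and it has a preimage under $J_b$ of norm at most $C\|v\|_{L^2(I)}$.
Finally, the norms in the statement are uniformly equivalent on these spaces, by Theorem \ref{thm: linear} with a larger $s$.
\end{proof}

\section{Nonlinear stability} \label{sec: nonlinear}

We need the following estimate, which is proven in Appendix \ref{sec: energy}.
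Its point is that the rate $\gamma$ does not depend on the number of derivatives.

\begin{lemma} \label{le: energy}
There is a $\gamma > 0$ such that for every integer $s \geq 2$ there are $\delta_s, C_s > 0$ for which the following holds when $|b - b_0| \leq \delta_s$.
\begin{enumerate}
	\item[(i)] Let $u$ be a smooth solution of \eqref{eq: reduced} on $[0,T]\times X'$ whose derivatives of order at most $s/2 + 2$ are bounded by $\delta_s$.
	If $\Sigma$ is the graph of a function $\varphi: X' \to [0,T]$ with $|\md\varphi| \leq \delta_s$, then
	\[
		\|u\|_{s,\Sigma} \leq C_se^{\gamma\max\varphi}\|u(0)\|_s.
	\]
	\item[(ii)] Every smooth symmetric two-tensor $v$ satisfies
	\[
		\|v(t)\|_s \leq C_se^{\gamma t}\|v(0)\|_s + C_s\int_0^te^{\gamma(t-t')}\|L_bv(t')\|_{s-1}\,\md t'.
	\]
\end{enumerate}
\end{lemma}

With $\alpha$ and $d$ from Theorem \ref{thm: linear}, we define
\[
	\vartheta := \frac\alpha{2\gamma+\alpha}, \qquad \varpi := \frac2\vartheta,
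\]
and we fix an integer $d_1$ such that
\begin{equation} \label{eq: d1}
	\frac d{d_1} \leq \frac\vartheta{4(\varpi+3)}.
\end{equation}
None of these numbers depends on $k$.
We then fix $s_0 \geq k + d_1 + n + 10$, large enough for Theorem \ref{thm: linear}.
By Sobolev embedding, $\|u(t)\|_{s_0}$ controls the pointwise bounds required in Lemma \ref{le: energy} for all $s \leq s_0 + d_1$.
From now on, $b$ lies in a neighborhood of $b_0$ on which the preceding results hold for all $s \leq s_0 + d_1 + 3$ that are used.
The constants $C$ depend only on these choices.

\begin{definition}
Let $\bu$ be smooth Cauchy data on $X$.
We call $(b,\bu)$ \emph{admissible of size $\e$} if $g_b + u$ satisfies the constraint equations and $\Upsilon_b(g_b + u) = 0$ on $\{0\}\times X$, and
\[
	\|\bu\|_{s_0+d} \leq \e, \qquad \|\bu\|_{s_0+d_1} \leq \e^{-\varpi}.
\]
\end{definition}

The gauge condition is easily arranged.
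On a spacelike slice $\{t = 0\}$, the vector $\Upsilon_b(g)$ is an invertible affine function of the derivatives $\d_tg_{0\nu}$, and these do not affect the first and second fundamental forms.
We can therefore adjust them so that $\Upsilon_b(g) = 0$.
If $\|\bu\|_{s_0}$ is small, this increases each norm $\|\bu\|_s$ with $s_0 \leq s \leq s_0 + d_1$ at most by a constant factor.

\begin{prop} \label{prop: step}
Let $(b,\bu)$ be admissible of sufficiently small size $\e$, and put
\[
	T := \frac{\log(1/\e)}{2\gamma+\alpha}.
\]
\begin{enumerate}
	\item[(i)] There is a smooth metric $g = g_b + u$ on $[0,T+1]\times X'$, with Cauchy data $\bu$ on $X$ and $\|u(t)\|_{s_0} \leq C\e^{1/2}$.
	It solves \eqref{eq: Einstein} on $[0,T+1]\times X$ and on $[T-1,T+1]\times X'$.
	\item[(ii)] There are a pair $(b_+,\bu_+)$, admissible of size $\e^{1+\vartheta/2}$, and an embedding $\iota: X \to [T-1,T+1]\times X'$, on which $g$ induces the same first and second fundamental forms as $g_{b_+} + u_+$ on $\{0\}\times X$.
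	Moreover,
	\[
		|b_+ - b| + \|\iota - (T,\mathrm{id})\|_{C^{s_0}} \leq C\e^{1/2}.
	\]
\end{enumerate}
\end{prop}

\begin{proof}
The choice of $T$ means that
\begin{equation} \label{eq: T}
	e^{-\alpha T}\e = \e^{1+\vartheta} = \left(e^{\gamma T}\e\right)^2.
\end{equation}

\textbf{Step 1: Existence up to time $T+1$.}
Extend $\bu$ to $X'$ by a linear extension operator which preserves smoothness and is bounded in all Sobolev norms.
We solve \eqref{eq: reduced} with these data.
No boundary conditions are needed, since the boundary is spacelike.
The equation determines the higher time derivatives at $t = 0$, so that $\|u(0)\|_s \leq C\|\bu\|_s$ for $s = s_0 + d$ and $s = s_0 + d_1$.
By Lemma \ref{le: energy} and a continuity argument, the solution exists and is smooth on $[0,T+1]\times X'$, with
\begin{equation} \label{eq: low}
	\|u(t)\|_{s_0+d} \leq Ce^{\gamma t}\e \leq C\e^{(1+\vartheta)/2}.
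\end{equation}
Lemma \ref{le: energy} with $s = s_0 + d_1$ then shows, for every graph $\Sigma$ of small slope, that
\begin{equation} \label{eq: high}
	\|u\|_{s_0+d_1,\Sigma} \leq C\e^{-\varpi-1/2}.
\end{equation}

By the Bianchi identity, $\Upsilon_b(g)$ solves a homogeneous linear wave equation.
By admissibility, its Cauchy data vanish on $X$.
Hence $\Upsilon_b(g) = 0$, and \eqref{eq: Einstein} holds, in the domain of dependence of $\{0\}\times X$.
This domain contains $[0,T+1]\times X$.
Over $X'\setminus X$ the covector $\md r$ is uniformly timelike, so a past directed causal curve starting there enters $\R\times X$ within a bounded time.
For small $\e$, the domain of dependence therefore also contains $[T-1,T+1]\times X'$.
This proves (i).

\textbf{Step 2: Comparison with the linear solution.}
Let $v$ solve $L_bv = 0$ with the same Cauchy data as $u$.
Since $u$ solves \eqref{eq: reduced}, the expression $L_bu$ is at least quadratic in $u$ and its first two derivatives.
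Thus $\|L_bu(t)\|_{s_0+1} \leq Ce^{2\gamma t}\e^2$ by \eqref{eq: low}, and $\|(u-v)(0)\|_{s_0+2} \leq C\e^2$.
Lemma \ref{le: energy} (ii) gives
\[
	\|(u-v)(t)\|_{s_0+2} \leq Ce^{2\gamma t}\e^2.
\]
Write $v = v_0 + v_1$ as in Theorem \ref{thm: linear} (ii), and let the superscript $T$ denote translation by $T$, so that $u^T(t) = u(T+t)$.
The space $V(L_b)$ is translation invariant, so $v_0^T \in V(L_b)$.
By \eqref{eq: T},
\begin{equation} \label{eq: comparison}
	\|u^T - v_0^T\|_{H^{s_0+2}(I)} \leq C\e^{1+\vartheta}.
\end{equation}

Since $\Upsilon_b(g_b + u^T) = 0$ on $I$, also $D_bu^T$ is at least quadratic.
From \eqref{eq: low} and \eqref{eq: comparison} we conclude that
\[
	\|v_0^T\|_{L^2(I)} \leq C\e^{(1+\vartheta)/2}, \qquad \|D_bv_0^T\|_{L^2(I)} \leq C\e^{1+\vartheta}.
\]
Proposition \ref{prop: gauge} therefore provides $\xi$ and $b'$ with
\begin{align}
	\|\xi\|_{C^{s_0+d_1+2}(I)} + |b'| &\leq C\e^{(1+\vartheta)/2}, \label{eq: xi} \\
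	\left\|u^T - K_b\xi - g_b'(b')\right\|_{H^{s_0+2}(I)} &\leq C\e^{1+\vartheta}. \label{eq: remainder}
\end{align}

\textbf{Step 3: New coordinates and parameters.}
Let $b_+ := b + b'$.
In Cartesian coordinates, define $\Psi := \mathrm{id} - \xi$ on $I_0 := [-\frac12,\frac12]\times X$.
It maps $I_0$ into $I$.
We set
\[
	\tilde u := \Psi^*(g_b + u^T) - g_{b_+}, \qquad \iota(x) := (T,0) + \Psi(0,x).
\]
By Taylor's formula, $\tilde u$ equals $u^T - K_b\xi - g_b'(b')$ plus terms which are quadratic in $(u^T,\xi,b')$.
Hence \eqref{eq: low}, \eqref{eq: xi} and \eqref{eq: remainder} give
\[
	\|\tilde u\|_{H^{s_0+1}(I_0)} \leq C\e^{1+\vartheta}.
\]
Let $\bu_+$ be the Cauchy data of $\tilde u$ on $\{0\}\times X$, adjusted to satisfy the gauge condition for $b_+$.
They are smooth, and they satisfy the constraints because $g$ solves \eqref{eq: Einstein} near $\iota(X)$.
By the trace theorem,
\[
	\|\bu_+\|_{s_0} \leq C\e^{1+\vartheta}.
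\]

For the top norm we use \eqref{eq: high} instead, so that no derivative is lost.
Indeed, $\tilde u = \Psi^*u^T + (\Psi^*g_b - g_{b_+})$.
The second term is bounded in $C^{s_0+d_1}$ by \eqref{eq: xi}, and $\iota(X)$ is contained in a graph of small slope.
Thus, for small $\e$,
\[
	\|\bu_+\|_{s_0+d_1} \leq C\e^{-\varpi-1/2} \leq \e^{-\varpi-1} = \left(\e^{1+\vartheta/2}\right)^{-\varpi}.
\]
Interpolating between the last two estimates, with $\theta := d/d_1$, and using \eqref{eq: d1}, we get
\[
	\|\bu_+\|_{s_0+d} \leq C\e^{(1+\vartheta)(1-\theta) - (\varpi+1/2)\theta} \leq C\e^{1+3\vartheta/4} \leq \e^{1+\vartheta/2}.
\]
This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: nonlinear}]
Let $s := s_0 + d_1$.

\textbf{Step 1: The iteration.}
We complete $(\bar g,\bar k)$ to Cauchy data, using the lapse and shift of $g_0$, and we arrange the gauge condition.
This gives a pair $(b_0,\bu_0)$ which is admissible of size $\e_0 := C\e$.
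Proposition \ref{prop: step} inductively yields pairs $(b_j,\bu_j)$ of size $\e_j$, where $\e_{j+1} = \e_j^{1+\vartheta/2}$, together with times $T_j$, metrics $g^{(j)}$ and embeddings $\iota_j$.
Since $\sum_j\e_j^{1/2} \leq C\e^{1/2}$, the parameters $b_j$ stay in the required neighborhood.
They converge to some $b$, and $|b - b_j| \leq C\e_j^{1/2}$.

\textbf{Step 2: Joining the pieces.}
The metric $g^{(j+1)}$ on $\{0\}\times X$ and the metric $g^{(j)}$ on $\iota_j(X)$ have the same first and second fundamental forms.
By geometric uniqueness for Einstein's equation \cite{FB52}, matching their normal geodesics defines an isometric embedding
\[
	\Pi_j: \left([0,t_*]\times X,\ g^{(j+1)}\right) \to \left([T_j-1,T_j+1]\times X',\ g^{(j)}\right).
\]
Here $t_* \in (0,\frac12)$ can be chosen independently of $j$, because both metrics are within $C\e_j^{1/2}$ of $g_{b_j}$ in $C^{k+3}$.
Dependence of geodesics on the metric and on their initial data also shows that $\Pi_j$ is within $C\e_j^{1/2}$ of translation by $T_j$ in $C^{k+1}$.
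Using a fixed cutoff in $t$, we interpolate in Cartesian coordinates between the translation near $t = 0$ and $\Pi_j$ near $t = t_*$.
Call the resulting local diffeomorphism $\tilde\Pi_j$.

Put $t_j := T_0 + \dots + T_{j-1}$, with $t_0 := 0$.
Up to time translations, we define $g$ to be $g^{(0)}$ on $[0,t_1]\times X$ and, for $j \geq 1$,
\[
	g := \begin{cases}
		\tilde\Pi_{j-1}^*\,g^{(j-1)} & \text{on } [t_j,t_j+t_*]\times X, \\
		g^{(j)} & \text{on } [t_j+t_*,t_{j+1}]\times X.
	\end{cases}
\]
The pieces fit together smoothly.
Hence $g$ solves \eqref{eq: Einstein} on $[0,\infty)\times X$ and induces the given data.

\textbf{Step 3: The decay rate.}
For $t_j + t_* \leq t \leq t_{j+1} + t_*$, and for $0 \leq t \leq t_*$ if $j = 0$, the derivatives of $g - g_b$ of order at most $k$ are bounded by $C\e_j^{1/2}$.
The times $T_j$ form a geometric sequence with ratio $1 + \vartheta/2$, so $t_{j+1} \leq (\varpi+1)T_j$.
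Consequently,
\[
	\e_j^{1/2} \leq \e_0^{1/4}e^{-(2\gamma+\alpha)T_j/4} \leq \e_0^{1/4}e^{-\alpha_0t_{j+1}}, \qquad \alpha_0 := \frac{2\gamma+\alpha}{4(\varpi+1)}.
\]
The rate $\alpha_0$ is independent of $k$, and the theorem follows.
\end{proof}

\appendix

\section{Growth of higher energies} \label{sec: energy}

\begin{proof}[Proof of Lemma \ref{le: energy}]
We prove (i).
The proof of (ii) is the same, with $g = g_b$ and a source term.

Let $g = g_b + u$, and let $N := \mu_{\max}^{-1}\d_t + f\d_r$ be minus the $g_0$-gradient of $t$.
It is future timelike for $g$ if $\delta_s$ is small.
For a vector valued function $\phi$, let $\mathcal E[\phi](t)$ be the flux through $\{t\}\times X'$ of the energy current of $g$ with multiplier $N$, plus the squared $L^2$ norm of $\phi$.
It is comparable to $\|\phi(t)\|_1^2$.
The flux through the boundary has the good sign, so
\begin{equation} \label{eq: basic}
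	\frac{\md}{\md t}\mathcal E[\phi] \leq C_0\,\mathcal E[\phi] - \int_{X'}\left(g^{\iota\nu}\d_\iota\d_\nu\phi\right)\cdot N\phi\ \md\mathrm{vol},
\end{equation}
where $\md\mathrm{vol}$ is a positive density and $C_0$ depends only on $g_0$.

Let $\Omega_{ij}$ be the rotation vector fields.
On Cartesian components, $L_{b_0}$ is the sum of
\[
	P_0 := -\mu_{\max}^{-1}\d_t^2 - 2f\d_t\d_r + \mu\d_r^2 + r^{-2}\sum_{i<j}\Omega_{ij}^2
\]
and a fixed first order operator.
Let $\Omega^J$ be a product of $|J|$ of the vector fields $\d_t$ and $\Omega_{ij}$, which all commute with $P_0$ and $\d_r$.
For $i + j \leq s - 1$ put
\[
	u_{i,J} := \d_r^i\Omega^Ju, \qquad \mathcal E_{i,j} := \sum_{|J|=j}\mathcal E[u_{i,J}].
\]
The sum of all $\mathcal E_{i,j}$ is comparable to $\|u(t)\|_s^2$.
We order the pairs $(i,j)$ first by $i + j$ and then by $i$.
Applying $\d_r^i\Omega^J$ to \eqref{eq: reduced}, with $|J| = j$, gives
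\[
	g^{\iota\nu}\d_\iota\d_\nu u_{i,J} = -i\mu'\d_ru_{i,J} + R_1 + R_2 + R_3,
\]
where $i$ is the number of radial derivatives and the remainders are as follows.
\begin{itemize}
	\item $R_1$ is the fixed first order operator applied to $u_{i,J}$.
	Its $L^2$ norm is at most $C_0\mathcal E[u_{i,J}]^{1/2}$, after enlarging $C_0$ independently of $i$ and $J$.
	\item $R_2$ contains the other terms that are linear in $u$ and have the coefficients of $L_{b_0}$.
	Those of order $i + j + 1$ are multiples of $\d_r^i\d_t\Omega^Ju$ and $\d_r^{i-1}\Omega_{kl}^2\Omega^Ju$.
	They occur only for $i \geq 1$ and are controlled by $\mathcal E_{i-1,j+1}$.
	All remaining terms have order at most $i + j$ and are controlled by energies of lower total order, or by the $L^2$ norm of $u$ if $i = j = 0$, in which case we count them in $R_1$.
	\item $R_3$ contains the terms that are nonlinear or carry a factor $b - b_0$.
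	They have order at most $s$, and in each product at most one factor has order greater than $s/2 + 2$.
	Hence $\|R_3\|_{L^2} \leq C_s\delta_s\|u(t)\|_s$.
\end{itemize}

The first term is the only one that could make the growth rate depend on $s$.
Its contribution to the right hand side of \eqref{eq: basic} is the integral of
\[
	i\,f\mu'\,|\d_ru_{i,J}|^2 + i\,\mu_{\max}^{-1}\mu'\,\d_ru_{i,J}\cdot\d_tu_{i,J}.
\]
The first summand is non-positive by \eqref{eq: f}.
In the second, $\d_tu_{i,J} = \d_r(\d_r^{i-1}\d_t\Omega^Ju)$ is controlled by $\mathcal E_{i-1,j+1}$.
By the Cauchy-Schwarz inequality, there is therefore a $\gamma_0$, independent of $s$, such that
\[
	\frac{\md}{\md t}\mathcal E_{i,j} \leq \gamma_0\,\mathcal E_{i,j} + C_s\sum_{(i',j')<(i,j)}\mathcal E_{i',j'} + C_s\delta_s\|u(t)\|_s^2.
\]
We sum these inequalities with positive weights that decrease rapidly along the ordering, and then choose $\delta_s$ small.
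The weighted sum $\mathcal E$ satisfies $\frac{\md}{\md t}\mathcal E \leq (\gamma_0+1)\mathcal E$.
This proves (i) for constant $\varphi$, with $\gamma := \gamma_0 + 1$.

For general $\varphi$, we apply the divergence theorem to the same currents in the region between $\{t = \min\varphi\}$ and $\Sigma$.
This region has bounded duration, and the bulk terms are controlled by $\|u(t)\|_s^2$.
Since $\Sigma$ is uniformly spacelike, the flux through it, together with the $L^2$ terms, controls $\|u\|_{s,\Sigma}^2$.
\end{proof}

\begin{thebibliography}{DFMSE09}

\bibitem[COS13]{COS13} E. Chaverra, N. Ortiz and O. Sarbach, \emph{Linear perturbations of self-gravitating spherically symmetric configurations}, Phys. Rev. D \textbf{87} (2013), 044015.

\bibitem[DHRT21]{DHRT21} M. Dafermos, G. Holzegel, I. Rodnianski and M. Taylor, \emph{The non-linear stability of the Schwarzschild family of black holes}, arXiv:2104.08222.

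\bibitem[DHRT22]{DHRT22} M. Dafermos, G. Holzegel, I. Rodnianski and M. Taylor, \emph{Quasilinear wave equations on asymptotically flat spacetimes with applications to Kerr black holes}, arXiv:2212.14093.

\bibitem[DR13]{DR13} M. Dafermos and I. Rodnianski, \emph{Lectures on black holes and linear waves}, Clay Math. Proc. \textbf{17} (2013), 97--205.

\bibitem[DFMSE09]{DFMSE09} \'O. Dias, P. Figueras, R. Monteiro, J. Santos and R. Emparan, \emph{Instability and new phases of higher-dimensional rotating black holes}, Phys. Rev. D \textbf{80} (2009), 111701.

\bibitem[Dya16]{D16} S. Dyatlov, \emph{Spectral gaps for normally hyperbolic trapping}, Ann. Inst. Fourier \textbf{66} (2016), 55--82.

\bibitem[Fan21]{F21} A. J. Fang, \emph{Nonlinear stability of the slowly-rotating Kerr-de Sitter family}, arXiv:2112.07183.

\bibitem[FB52]{FB52} Y. Four\`es-Bruhat, \emph{Th\'eor\`eme d'existence pour certains syst\`emes d'\'equations aux d\'eriv\'ees partielles non lin\'eaires}, Acta Math. \textbf{88} (1952), 141--225.

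\bibitem[GZ21]{GZ21} J. Galkowski and M. Zworski, \emph{Analytic hypoellipticity of Keldysh operators}, Proc. Lond. Math. Soc. \textbf{123} (2021), 498--516.

\bibitem[GLPP05]{GLPP05} G. W. Gibbons, H. L\"u, D. N. Page and C. N. Pope, \emph{The general Kerr-de Sitter metrics in all dimensions}, J. Geom. Phys. \textbf{53} (2005), 49--73.

\bibitem[GL93]{GL93} R. Gregory and R. Laflamme, \emph{Black strings and $p$-branes are unstable}, Phys. Rev. Lett. \textbf{70} (1993), 2837--2840.

\bibitem[HHOY07]{HHOY07} N. Hamamoto, T. Houri, T. Oota and Y. Yasui, \emph{Kerr-NUT-de Sitter curvature in all dimensions}, J. Phys. A \textbf{40} (2007), F177--F184.

\bibitem[Hin17]{H17} P. Hintz, \emph{Resonance expansions for tensor-valued waves on asymptotically Kerr-de Sitter spaces}, J. Spectr. Theory \textbf{7} (2017), 519--557.

\bibitem[Hin18]{H18} P. Hintz, \emph{Non-linear stability of the Kerr-Newman-de Sitter family of charged black holes}, Ann. PDE \textbf{4} (2018), Paper No. 11.

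\bibitem[Hin26]{H26} P. Hintz, \emph{Nonlinear stability of subextremal Kerr black holes}, arXiv:2606.28253.

\bibitem[HPV25]{HPV25} P. Hintz, O. Petersen and A. Vasy, \emph{Conditional non-linear stability of Kerr-de Sitter spacetimes in the full subextremal range}, arXiv:2508.06620.

\bibitem[HV18]{HV18} P. Hintz and A. Vasy, \emph{The global non-linear stability of the Kerr-de Sitter family of black holes}, Acta Math. \textbf{220} (2018), 1--206.

\bibitem[Hol10]{Ho10} G. Holzegel, \emph{Stability and decay-rates for the five-dimensional Schwarzschild metric under biaxial perturbations}, Adv. Theor. Math. Phys. \textbf{14} (2010), 1245--1372.

\bibitem[HKW20]{HKW20} P.-K. Hung, J. Keller and M.-T. Wang, \emph{Linear stability of higher dimensional Schwarzschild spacetimes: decay of master quantities}, Ann. PDE \textbf{6} (2020), Paper No. 7.

\bibitem[IK03]{IK03} A. Ishibashi and H. Kodama, \emph{Stability of higher-dimensional Schwarzschild black holes}, Prog. Theor. Phys. \textbf{110} (2003), 901--919.

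\bibitem[IK11]{IK11} A. Ishibashi and H. Kodama, \emph{Perturbations and stability of static black holes in higher dimensions}, Prog. Theor. Phys. Suppl. \textbf{189} (2011), 165--209.

\bibitem[KS23]{KS23} S. Klainerman and J. Szeftel, \emph{Kerr stability for small angular momentum}, Pure Appl. Math. Q. \textbf{19} (2023), 791--1678.

\bibitem[KI03]{KI03} H. Kodama and A. Ishibashi, \emph{A master equation for gravitational perturbations of maximally symmetric black holes in higher dimensions}, Prog. Theor. Phys. \textbf{110} (2003), 701--722.

\bibitem[KI04]{KI04} H. Kodama and A. Ishibashi, \emph{Master equations for perturbations of generalized static black holes with charge in higher dimensions}, Prog. Theor. Phys. \textbf{111} (2004), 29--73.

\bibitem[KZ07]{KZ07} R. A. Konoplya and A. Zhidenko, \emph{Stability of multidimensional black holes: complete numerical analysis}, Nuclear Phys. B \textbf{777} (2007), 182--202.

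\bibitem[KZ09]{KZ09} R. A. Konoplya and A. Zhidenko, \emph{Instability of higher-dimensional charged black holes in the de Sitter world}, Phys. Rev. Lett. \textbf{103} (2009), 161101.

\bibitem[PV21]{PV21} O. Petersen and A. Vasy, \emph{Analyticity of quasinormal modes in the Kerr and Kerr-de Sitter spacetimes}, arXiv:2104.04500.

\bibitem[Sze26]{S26} J. Szeftel, \emph{Kerr stability in the full subextremal range}, arXiv:2609.40068.

\bibitem[Tan16]{T16} K. Tanabe, \emph{Instability of the de Sitter Reissner-Nordstrom black hole in the $1/D$ expansion}, Class. Quantum Grav. \textbf{33} (2016), 125016.

\bibitem[Vas13]{V13} A. Vasy, \emph{Microlocal analysis of asymptotically hyperbolic and Kerr-de Sitter spaces (with an appendix by Semyon Dyatlov)}, Invent. Math. \textbf{194} (2013), 381--513.

\bibitem[WZ11]{WZ11} J. Wunsch and M. Zworski, \emph{Resolvent estimates for normally hyperbolic trapped sets}, Ann. Henri Poincar\'e \textbf{12} (2011), 1349--1385.

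\end{thebibliography}
\end{document}
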